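\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage{algorithm,algpseudocode,enumerate,natbib,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Mass}{\mathsf{Mass}}
\newcommand{\WP}{\mathsf{WP}}
\newcommand{\rmd}{\mathrm{d}}

\begin{document}
\title{Nested Smoothing Markov chain Monte Carlo\\ and the cost of sampling thin curved targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We introduce Nested Smoothing Markov chain Monte Carlo (NSM), a sampler for densities whose mass lies along thin curved ridges. It evaluates the unnormalized density and needs no forward model, metric or parametric family of transformations. The target must satisfy a Poincar\'e inequality and be locally log-concave in some unknown curvilinear coordinates or, more generally, for some unknown Riemannian metric. If the log-density on $\R^d$ is $\kappa$-Lipschitz, so that ridges may be as thin as $1/\kappa$, and the other regularity constants are bounded, NSM reaches total variation error $\varepsilon$ with $(d\log\kappa)^{O(\log\log\kappa)}\log^3(1/\varepsilon)$ evaluations. Earlier guarantees for such targets are polynomial in $\kappa$. We also prove a matching lower bound for all randomized algorithms: for $\kappa=d^k$, with $k$ between a constant and $d$, the optimal cost per independent sample is $d^{\Theta(\log k)}$. In particular, polynomial-time sampling of log-concave densities does not survive a smooth change of variables close to the identity.\\
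\textbf{keywords}: Adaptive MCMC, Curved ridges, Geodesic convexity, Local adaptation, Query complexity.
\end{abstract}

\section{Introduction}
\label{sec:intro}
We study how many evaluations of an unnormalized density are needed to sample from it when its mass is concentrated near a thin curved set. Such targets appear whenever the data determine some nonlinear functions of the parameters much more precisely than others \citep{raftery2010}. They are a main motivation for the Adaptive Incremental Mixture sampler (AIMM) of \citet{maire2019}, which learns the shape of a target by adding local Gaussian components to an independence proposal, and two of its three benchmarks are of this kind. Behind this line of work is a basic question. If a sampler knows nothing of the geometry and may adapt in any way, what does a thin curved ridge cost?

For straight ridges the answer is known. A log-concave density can be rounded and sampled at a cost polynomial in the dimension and in the logarithm of the ratio of its length scales \citep{lv2006,lv2007}. Covariance adaptation \citep{haario2001} is the practical form of this idea; see \citet{hird2026} for a non-asymptotic analysis. No linear map straightens a curved ridge, however, and random walk Metropolis slows down polynomially as the ridge narrows \citep{beskos2018}. General guarantees without log-concavity grow polynomially with the smoothness constant of the log-density \citep{chen2022,guo2026}. For uniform laws on nonconvex bodies they grow polynomially with the inverse width \citep{vw2026}. Analyses of hit-and-run on deformed convex sets and bent targets \citep{abbasi2017,lorler2026} do not remove this dependence.

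The known remedies need more than density evaluations. Riemannian methods are given a metric or its geodesics \citep{girolami2011,goyal2019}. Manifold lifting uses the forward model and its derivatives \citep{au2023}. Transport map samplers need a parametric family that contains a good map \citep{parno2018}. Score-based reductions are given the scores of smoothed versions of the target \citep{wainwright2025}.

In this paper we answer the question for a nonparametric class: targets that satisfy a Poincar\'e inequality and are locally log-concave in an unknown curved geometry. Let $\kappa$ be the Lipschitz constant of the log-density. We construct a sampler whose cost is $(d\log\kappa)^{O(\log\log\kappa)}$. To our knowledge it is the first for this class whose cost is smaller than every power of $\kappa$. We then show that the growing exponent is unavoidable, even with access to all derivatives. The lower bound applies to each of exponentially many samples, so it cannot be amortized by a period of adaptation.

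The algorithm rests on one observation. Within a ball of radius $r$, curvature displaces mass by only $O(r^2)$. After smoothing at a scale somewhat larger than $r^2$, the target restricted to this ball is therefore almost log-concave, and linear adaptation suffices to integrate it. Evaluating the smoothed density is the same integration problem on a much smaller ball. The radius is essentially squared at each level, and reaches $1/\kappa$ after $O(\log\log\kappa)$ levels.

Several ingredients are borrowed. Annealing with repeated rounding comes from \citet{lv2006}. We use pseudo-marginal kernels \citep{andrieu2009} and analyse them by weak Poincar\'e inequalities, as in \citet{andrieu2022}. The outer chain is a form of simulated tempering \citep{marinari1992}, and turns rough mass estimates into accurate samples in the manner of \citet{sinclair1989}. Its analysis is close to that of the proximal sampler \citep{chen2022}. A recursion over smoothing levels was used by \citet{huang2024} to estimate scores, under assumptions that do not cover thin targets. The convexity of small balls in curved coordinates is classical \citep[see][]{polyak2001}. Hard instances built from maxima of simple terms go back to \citet{ny1983}.

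Section~\ref{sec:ex} shows on a planar example why Gaussian mixtures are not enough. Section~\ref{sec:nsm} defines the sampler and Section~\ref{sec:main} states the two bounds. Section~\ref{sec:examples} checks the assumptions for several families of targets, and Section~\ref{sec:disc} discusses what remains open. The main proofs are in the appendices.

\section{Introductory example}
\label{sec:ex}
Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line.

\begin{example}
\label{ex:banana}
For $0<h\le1/2$, consider the banana-shaped density
\[
\pi_h(x)\propto\exp\{-x_1^2/2-(x_2-x_1^2)^2/(2h^2)\},\qquad x\in\R^2 .
\]
\end{example}

An independence sampler whose proposal $Q$ is a mixture of $n$ Gaussians has stationary acceptance rate at most $Cnh^{1/5}$ on $\pi_h$, however the components are chosen. To see this, note that the rate is at most $\int\min(\pi_h,Q)$. This is at most the sum of the overlaps $\int\min(\pi_h,q)$ over the components $q$.

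Under $q$, let $x_1$ have mean $m$ and standard deviation $\sigma$, and put $t^2=2\log(1/h)$. Considering the strip $|x_1-m|\le t\sigma$ bounds the overlap by $t\sigma+2h$. Next write $x_2=ax_1+\zeta$ with $\zeta$ independent of $x_1$. Given $\zeta$, the values of $x_1$ with $|x_2-x_1^2|\le th$ form a set of length at most $2\sqrt{2th}$. Considering this tube bounds the overlap by $2\sqrt{th}/\sigma+2h$. The smaller of the two bounds is at most $\sqrt2\,t^{3/4}h^{1/4}+2h\le Ch^{1/5}$.

A Gaussian mixture must thus grow polynomially in $1/h$ to keep a constant acceptance rate. We shall see that NSM samples $\pi_h$ to any fixed accuracy with $\exp\{O((\log\log(1/h))^2)\}$ evaluations as $h\to0$, without being told that the ridge is a parabola.

\section{Nested Smoothing MCMC}
\label{sec:nsm}
The target is $\pi\propto e^{-V}$ on $\R^d$. The algorithm receives a starting point $x_*$, an accuracy $\varepsilon$, and the two constants $\kappa\ge3$ and $\Lambda\ge2$ of Section~\ref{sec:assume}. Set
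\[
M=d\Lambda\log\kappa,\qquad K=\max\{2,\ \log\kappa/\log M\}.
\]
We write $B(x,r)$ for the closed Euclidean ball and $\omega_r$ for its volume. The tuning parameters $N\ge M$, $n$, $t$, $\sigma$ and $t'$ below are fixed in Appendix~\ref{app:upper}.

\subsection{Transition kernel}
Let $\mathsf Y$ be $\R^d$ or $\{0,\dots,L\}\times\R^d$, with its natural reference measure. Let $R$ be a symmetric proposal kernel on $\mathsf Y$, and let $Q(y,\cdot)$ be the law of a nonnegative random weight. The kernel $P[R,Q]$ acts on pairs $(y,w)$ with $w>0$. With probability $1/2$ it does nothing. Otherwise it takes $y'=y$ or $y'\sim R(y,\cdot)$ with equal probabilities, draws $w'\sim Q(y',\cdot)$, and moves to $(y',w')$ with probability $1\wedge(w'/w)$. It is reversible with respect to
\begin{equation}
\label{eq:Pi}
\Pi(\rmd y,\rmd w)\propto w\,Q(y,\rmd w)\,\rmd y .
\end{equation}
For a matrix or scalar $S$, let $R_S(y,\cdot)$ be the law of $y+S\xi$, where $\xi$ is uniform on $B(0,(d+1)^{-1/2})$.

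\subsection{Scales and windows}
Put $r_1=N^{-2}$ and $r_{j+1}=Nr_j^2$, so that $r_j=N^{-1-2^{j-1}}$. Let $J$ be the first index with $r_J\le1/(2\kappa)$. Since $N\ge M>2$,
\begin{equation}
\label{eq:J}
J\le2+\log_2K\le2M .
\end{equation}
A \emph{window of level $j$} is an intersection of at most $j$ balls with radii at most $r_1$, one of which has radius at most $r_j$. For a window $D$ define $Z(D,\beta)=\int_De^{-\beta V}$.

Cost is measured by the number of evaluations of $V$. Computing the volume of a window and drawing uniformly from it need no evaluations, and we take these operations to be exact.

\subsection{Mass estimator}
For every $\lambda>0$, Fubini's theorem gives
\begin{equation}
\label{eq:fubini}
Z(D,\beta)=\int\omega_\lambda^{-1}Z(D\cap B(y,\lambda),\beta)\,\rmd y .
\end{equation}
Algorithm~\ref{alg:mass} estimates this integral by annealing, and estimates the integrand by calling itself. With $H=1+d\log\kappa$, the inverse temperatures leading to $\beta\in(0,1]$ are
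\begin{equation}
\label{eq:schedule}
\beta_0=0,\qquad\beta_1=\beta\wedge\kappa^{-1},\qquad\beta_{i+1}=\beta\wedge\Big(1+\frac1{2H}\Big)\beta_i\quad(i\ge1).
\end{equation}
They reach $\beta$ at an index $I\le\bar I:=\lceil2+4H\log\kappa\rceil$. We write $\Mass^*_j$ for the median of an odd number of independent runs of $\Mass_j$. This number is also fixed in Appendix~\ref{app:upper}.

\begin{algorithm}
\caption{$\Mass_j(D,\beta)$, for a window $D$ of level $j$ and $\beta\in[0,1]$}
\label{alg:mass}
\begin{algorithmic}[1]
\State If $\vol D=0$ or $\beta=0$, return $\vol D$.
\State If $j=J$, return $e^{-\beta V(x)}\vol D$ for a point $x\in D$.
\State Put $\lambda=r_{j+1}$. Let $Q_i(y,\cdot)$ be the law of $\Mass^*_{j+1}(D\cap B(y,\lambda),\beta_i)/\omega_\lambda$.
\State Draw $n$ independent particles $(y,w)$, where $y$ is the sum of independent uniform points of $D$ and $B(0,\lambda)$, and $w\sim Q_0(y,\cdot)$.
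\For{$i=0,\dots,I-1$}
\State For each particle draw $w'\sim Q_{i+1}(y,\cdot)$.
\State Let $\rho_i$ be the average of the ratios $w'/w$. Replace each $w$ by $w'$.
\State Remove the first $d+1$ particles, with positions $y_0,\dots,y_d$.
\State Put $S=\sigma[y_1-y_0,\dots,y_d-y_0]$.
\State Move each remaining particle by $t$ steps of $P[R_S,Q_{i+1}]$.
\EndFor
\State Return $\rho_0\cdots\rho_{I-1}\vol D$.
\end{algorithmic}
\end{algorithm}

\subsection{NSM}
The outer chain moves through space and through smoothing scales. Let $s_\ell=r_1(1+1/d)^{-\ell}$, and let $L\ge0$ be the first index with $s_L\le1/\kappa$. From $(\ell,y)$, the proposal $R^\circ$ moves $y$ by $R_{s_\ell}$ with probability $1/2$. Otherwise it keeps $y$ and picks one of $\ell\pm1$ at random, keeping $\ell$ if the choice falls outside $\{0,\dots,L\}$. The weight at $(\ell,y)$, whose law we denote by $Q^\circ$, is
\[
\Mass_1^*(B(y,s_\ell),1)/\omega_{s_\ell}\quad\text{if }\ell<L,\qquad e^{-V(y)}\quad\text{if }\ell=L .
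\]
By \eqref{eq:Pi}, the invariant measure restricted to $\ell=L$ is exactly proportional to $\pi$. Errors in the mass estimates affect only the speed of the chain.

\begin{algorithm}
\caption{Nested Smoothing MCMC}
\label{alg:nsm}
\begin{algorithmic}[1]
\For{$n'=\lceil e^4(L+1)\log(3/\varepsilon)\rceil$ independent runs}
\State Start from $\ell=L$, $y$ uniform on $B(x_*,1/\kappa)$ and $w=e^{-V(y)}$.
\State Make $t'$ steps of $P[R^\circ,Q^\circ]$.
\EndFor
\State Return the final position of the first run that ends with $\ell=L$, or $x_*$ if none does.
\end{algorithmic}
\end{algorithm}

\section{Complexity of NSM}
\label{sec:main}

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for operator norms and total variation distances. A probability measure $\mu$ has Poincar\'e constant at most $P$ if $\Var_\mu f\le P\int|\nabla f|^2\rmd\mu$ for all bounded $C^1$ functions $f$. A Riemannian metric $g$ on $\R^d$ has norm $|\cdot|_g$, Ricci curvature $\operatorname{Ric}_g$ and Christoffel symbols $\Gamma$. Its geodesics solve $\gamma''=-\Gamma(\gamma',\gamma')$.

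\subsection{Assumptions}
\label{sec:assume}
\begin{enumerate}[\textbf{A}1.]
\item $V:\R^d\to\R$ is $\kappa$-Lipschitz.
\item For each ball $B$ of radius $1/\Lambda$ there is a smooth metric $g$ on $\R^d$ with
\[
\tfrac12|v|\le|v|_g\le2|v|,\qquad|\Gamma(u,v)|\le\Lambda|u||v|,\qquad\operatorname{Ric}_g\ge-\Lambda^2g ,
\]
such that $V=U+W$ on $B$, where $W$ is $\Lambda$-Lipschitz and $U$ is convex along every $g$-geodesic contained in $B$.
\item $\pi$ has Poincar\'e constant at most $\Lambda$.
\item $V(x_*)\le\inf V+\Lambda$.
\end{enumerate}
The constant $\kappa$ measures thinness and may be exponentially large. The constant $\Lambda$ controls the curvature and the large-scale connectivity. The metric and the decomposition in \textbf{A}2 are unknown and may differ from ball to ball. There is no restriction on the dimension of the ridge or on the number of different widths. The target may have several modes.

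\subsection{Main complexity results}

\subsubsection{Upper bound}
\begin{theorem}
\label{thm:upper}
Assume \textbf{A}1--\textbf{A}4 and let $0<\varepsilon\le1/2$. The law of the output of NSM is within $\varepsilon$ of $\pi$ in total variation, and the number of evaluations of $V$ is at most
\[
M^{C\log K}\log^3(1/\varepsilon).
\]
\end{theorem}
We prove this in Appendix~\ref{app:upper}.

\begin{remark}
For every $\delta>0$ we have $M^{C\log K}\le(d\Lambda)^{C_\delta}\kappa^\delta$, with $C_\delta$ depending only on $\delta$. For fixed $d$ and $\Lambda$ this factor is $\exp\{O((\log\log\kappa)^2)\}$.
\end{remark}

\begin{remark}
\label{rem:local}
The outer chain stays within distance $R_*=t'+1\le M^C\log(1/\varepsilon)$ of $x_*$. If \textbf{A}1 and \textbf{A}2 hold only on $B(x_*,R_*+2)$, the theorem remains true with error $C\varepsilon$; see Appendix~\ref{app:end}. Potentials whose gradients grow polynomially are therefore allowed.
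\end{remark}

\subsubsection{Lower bound}
The next result concerns arbitrary randomized algorithms. They are given $x_*$, choose their queries adaptively and have unlimited computing power.

\begin{theorem}
\label{thm:lower}
There are absolute constants $C_0$, $\Lambda_0$ and $c>0$ with the following property. Let $C_0\le k\le d$, $\kappa=d^k$ and $1\le n\le2^{d/3}$. Suppose that, on every target satisfying \textbf{A}1--\textbf{A}4 with $\Lambda=\Lambda_0$, an algorithm makes at most $q$ queries and outputs $n$ points whose joint law is within $1/2$ of $\pi^{\otimes n}$. Then
\[
q\ge n\,d^{\,c\log k}.
\]
This holds even if a query returns $V$ and all its derivatives, and the algorithm need only succeed on targets such that
\begin{enumerate}[(i)]
\item $V$ is $C^\infty$ and $\|\nabla^2V\|\le\kappa$;
\item $V\circ T^{-1}$ is convex on $\R^d$ for a smooth diffeomorphism $T$ with $\|T-\mathrm{id}\|_{C^2}\le d^{-2}$.
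\end{enumerate}
\end{theorem}
We prove this in Appendix~\ref{app:lower}. In this range $M\le d^C$ and $K\le k$, so the two theorems match.

\begin{corollary}
For $\Lambda=\Lambda_0$, $\kappa=d^k$ and $C_0\le k\le d$, the minimax number of evaluations needed to sample with error $1/2$ under \textbf{A}1--\textbf{A}4 is $d^{\Theta(\log k)}$. No sampler for this class has cost polynomial in $d$ and $\log\kappa$.
\end{corollary}

\section{Examples}
\label{sec:examples}
In applications \textbf{A}2 usually comes from a chart. Suppose that each $x$ has a smooth map $\Psi$ on $B(x,1/\Lambda_1)$ with $\Psi(x)=x$, $D\Psi(x)=I$ and $\|D^2\Psi\|\le\Lambda_1$. Suppose also that, on this ball, $V$ is a convex function of $\Psi$ plus a $\Lambda_1$-Lipschitz function. Then \textbf{A}2 holds with $\Lambda$ a large constant multiple of $\Lambda_1$.

Indeed, take a standard cutoff $\chi$ equal to $1$ on $B(x,1/\Lambda)$ and supported in $B(x,2/\Lambda)$. The map $\tilde\Psi=\mathrm{id}+\chi\,(\Psi-\mathrm{id})$ has $\|D\tilde\Psi-I\|\le1/2$ and $\|D^2\tilde\Psi\|\le C\Lambda_1$. The pullback of the Euclidean metric by $\tilde\Psi$ is flat and has $\Gamma=(D\tilde\Psi)^{-1}D^2\tilde\Psi$. Its geodesics are the curves that $\tilde\Psi$ maps to straight lines traversed at constant speed.

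\subsection{Transformed log-concave distributions}
\begin{example}
\label{ex:transform}
Let $Y$ have density proportional to $e^{-\Phi}$, with $\Phi$ finite and convex. Let $\pi$ be the law of $T^{-1}(Y)$, where $T$ is a smooth diffeomorphism with $\|(DT)^{-1}D^2T\|\le\Lambda_2$.
\end{example}
Here $V=\Phi\circ T-\log|\det DT|$, and the last term is $d\Lambda_2$-Lipschitz. By Gr\"onwall's inequality, $\Psi=x+DT(x)^{-1}(T-T(x))$ is a chart as above with $\Lambda_1=3d\Lambda_2$. If $T^{-1}$ is $\Lambda_3$-Lipschitz, the Poincar\'e constant of $\pi$ is at most $C\Lambda_3^2\operatorname{tr}\operatorname{Cov}Y$ \citep{bobkov1999}. The small scales of $Y$ enter only through $\kappa$.

\subsection{Ridge-like posteriors}
\begin{example}
Let $V=W+\Phi\circ\mathcal G$. Here $e^{-W}$ is a prior with $W$ $\Lambda_2$-Lipschitz, $\Lambda_2\ge1$, and $\Phi$ is finite and convex. The forward model $\mathcal G:\R^d\to\R^m$, $m\le d$, is smooth, with $\|D^2\mathcal G\|\le\Lambda_2$ and all $m$ singular values of $D\mathcal G$ at least $1/\Lambda_2$.
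\end{example}
Using the pseudoinverse of $D\mathcal G(x)$, set
\[
\Psi(x')=x'+D\mathcal G(x)^+\{\mathcal G(x')-\mathcal G(x)-D\mathcal G(x)(x'-x)\}.
\]
Then $\mathcal G$ is an affine function of $\Psi$, and we may take $\Lambda_1=\Lambda_2^2$. So \textbf{A}2 holds uniformly over these log-concave noise models and over all noise levels. Assumption \textbf{A}3 must be checked separately.

\subsection{Example \ref{ex:banana} (ctd.)}
This is Example~\ref{ex:transform} with $T(x)=(x_1,x_2-x_1^2)$ and $\Lambda_2=2$. For standard normal $u$, the criterion of \citet{muckenhoupt1972} gives $\Var f(u)\le C\,\E\{f'(u)^2/(1+u^2)\}$. Write $x=(u,u^2+hv)$ with $u,v$ independent standard normals. Tensorizing this inequality with the Gaussian Poincar\'e inequality in $v$ gives \textbf{A}3 with an absolute constant. On $B(0,r)$, $r\ge1$, the potential is $Cr^3h^{-2}$-Lipschitz. For fixed $\varepsilon$ and small $h$, Remark~\ref{rem:local} therefore applies with $x_*=0$ and $\kappa=h^{-3}$. This gives the cost announced in Section~\ref{sec:ex}.

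\section{Discussion}
\label{sec:disc}
AIMM and NSM both learn local covariance matrices from simulated points. AIMM stores them in one global proposal, which must become large when the ridge is thin. NSM learns them inside a window and then discards them. Theorem~\ref{thm:lower} shows that, in the worst case, storing them could improve only the constant in the exponent.

The results are about complexity. We have not optimized the polynomial factors, which are large, and we do not propose NSM in its present form as a practical method. It also relies on $V$ being finite away from the ridge, since annealing uses those values to find the ridge in each window.

The hard targets have a growing number of widely separated widths, and their convex potentials are close to polyhedral. We do not know whether a cost polynomial in $d$ and $\log\kappa$ is possible when the convex potential becomes well conditioned after a linear map. The best constant in the exponent is also open.

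\begin{appendices}

\section{Proof of Theorem \ref{thm:upper}}
\label{app:upper}
We first show that a smoothed window is nearly log-concave. We then prove three mixing lemmas, analyse the mass estimator, and finally treat the outer chain.

For a probability density $p$ and a symmetric kernel $R$, write
\[
\Dir_p(f)=\frac12\iint\{f(y)-f(y')\}^2\min\{p(y),p(y')\}\,R(y,\rmd y')\,\rmd y .
\]
For $A\ge1$ and $s\ge0$, we say that $(p,R)$ satisfies $\WP(A,s)$ if
\[
\Var_pf\le A\,\Dir_p(f)+s\|f\|_\infty^2\qquad\text{for all bounded }f .
\]
We use the following published results.
\begin{enumerate}[\textbf{F}1.]
\item Let a complete manifold have $\operatorname{Ric}_g\ge-\Lambda^2g$, and let $0<t<1$. Suppose that nonnegative functions satisfy
\[
f(\gamma(t))\ge e^{\Lambda^2t(1-t)d_g(\gamma(0),\gamma(1))^2/2}f_0(\gamma(0))^{1-t}f_1(\gamma(1))^t
\]
for all minimizing geodesics $\gamma$ on $[0,1]$. Then $\int f\ge(\int f_0)^{1-t}(\int f_1)^t$ for the Riemannian volume \citep{cms2006}.
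\item An isotropic log-concave density $G$ on $\R^d$ has one-dimensional marginal densities at most $1$. It satisfies $G(v)\ge e^{-Cd}\sup G$ for $|v|\le1/9$ \citep[Section 5]{lv2007}.
\item A log-concave law with covariance $\Sigma$ has Poincar\'e constant at most $C\operatorname{tr}\Sigma$ \citep{bobkov1999}.
\item The uniform density on a ball of radius $r$, with the kernel $R_r$, satisfies $\WP(Cd^2,0)$. This is the conductance bound $c/d$ of \citet[Section 4]{mathe2007} combined with Cheeger's inequality.
\end{enumerate}

\subsection{Smoothing removes curvature}
\begin{lemma}
\label{lem:lc}
Assume \textbf{A}2. Let $D$ be a finite intersection of balls with radii at most $1/(10\Lambda)$. Suppose that $\vol D>0$ and that one of the radii is at most $r\le1/(10\Lambda)$. Let $\beta\in[0,1]$ and $\lambda>0$, and let $p(y)$ be the probability density proportional to $Z(D\cap B(y,\lambda),\beta)$. Then $p\le e^\eta G$ for a log-concave probability density $G$, where $\eta=Cd^2\Lambda(r+r^2/\lambda)$.
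\end{lemma}

\begin{proof}
Apply \textbf{A}2 to a ball centred in $D$. This ball contains $D$. Let $\gamma$ be a minimizing geodesic on $[0,1]$ with endpoints in $D$. Its $g$-length is at most $4r$, so $|\gamma'|\le8r$ and $|\gamma''|\le64\Lambda r^2$. Hence
\begin{equation}
\label{eq:chord}
|\gamma(t)-(1-t)\gamma(0)-t\gamma(1)|\le\rho:=8\Lambda r^2 .
\end{equation}
If $z$ is the centre of one of the balls defining $D$, then $|\gamma-z|\le1/\Lambda$, and so
\[
(|\gamma-z|^2)''\ge2|\gamma'|^2(1-\Lambda|\gamma-z|)\ge0 .
\]
Thus $\gamma$ stays in each of these balls, and therefore in $D$.

Put $m_s(y)=Z(D\cap B(y,s),\beta)$ and $y_t=(1-t)y_0+ty_1$. By \eqref{eq:chord} and the convexity of $U$ along $\gamma$, \textbf{F}1 applies to
\[
f_i=e^{-\beta U}\mathbf 1_{D\cap B(y_i,s)}\quad(i=0,1),\qquad f=e^{2\Lambda^2r^2-\beta U}\mathbf 1_{D\cap B(y_t,s+\rho)} .
\]
The measure $e^{-\beta V}\rmd x$ has density $e^{-\beta W}(\det g)^{-1/2}$ with respect to $e^{-\beta U}\rmd\!\vol_g$. Since $\partial_u\log\sqrt{\det g}=\operatorname{tr}\Gamma(u,\cdot)$, the logarithm of this density oscillates by at most $4d\Lambda r$ on $D$. With $\theta=6d\Lambda r$ we obtain
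\[
m_{s+\rho}(y_t)\ge e^{-\theta}m_s(y_0)^{1-t}m_s(y_1)^t .
\]
As $m_s$ increases with $s$, induction gives, for convex combinations of at most $d+2$ points,
\begin{equation}
\label{eq:multi}
\prod_im_\lambda(y_i)^{t_i}\le e^{(d+1)\theta}\,m_{\lambda+(d+1)\rho}\Big(\sum_it_iy_i\Big).
\end{equation}

Let $\bar m(y)$ be the supremum of the left side over all finite convex combinations equal to $y$. It is a log-concave majorant of $m_\lambda$. By Carath\'eodory's theorem, applied to the points $(y_i,\log m_\lambda(y_i))\in\R^{d+1}$, combinations of $d+2$ points suffice. Now \eqref{eq:multi} and \eqref{eq:fubini} give
\[
\int\bar m\le e^{(d+1)\theta}\{1+(d+1)\rho/\lambda\}^d\int m_\lambda\le e^\eta\int m_\lambda .
\]
Take $G=\bar m/\int\bar m$.
\end{proof}

\subsection{Three mixing lemmas}
\begin{lemma}
\label{lem:smooth}
Let $\mu$ have Poincar\'e constant at most $P$. For any $s_0>0$ and $L\ge0$, let $s_\ell=s_0(1+1/d)^{-\ell}$ and define $R^\circ$ accordingly. Put
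\[
p(\ell,y)=\frac{\mu(B(y,s_\ell))}{(L+1)\,\omega_{s_\ell}} .
\]
Then $(p,R^\circ)$ satisfies $\WP(A,0)$ with $A=Cd^4(L+1)^2(1+P/s_0^2)$.
\end{lemma}

\begin{proof}
Let $\nu_x$ be the density under which $\ell$ is uniform and $y$ is uniform on $B(x,s_\ell)$. Then $p=\int\nu_x\,\mu(\rmd x)$. A minimum of integrals is at least the integral of the minimum, so $\Dir_p(f)\ge\int\Dir_{\nu_x}(f)\,\mu(\rmd x)$.

Fix $x$ and write $f_\ell=f(\ell,\cdot)$. Let $a_\ell$ and $v_\ell$ be the mean and variance of $f_\ell$ on $B(x,s_\ell)$. Let $q_\ell$ be the mean of $(f_\ell-f_{\ell+1})^2$ on $B(x,s_{\ell+1})$, and put $\Theta(x)=\sum_{\ell\le L}v_\ell+\sum_{\ell<L}q_\ell$. Consecutive balls have volume ratio at most $e$. Together with \textbf{F}4, this gives
\[
\Theta(x)\le Cd^2(L+1)\,\Dir_{\nu_x}(f),\qquad(a_\ell-a_{\ell+1})^2\le3(ev_\ell+q_\ell+v_{\ell+1}).
\]
By the second bound and the Cauchy--Schwarz inequality, $\int(f-a_0)^2\rmd\nu_x\le C(L+1)\Theta(x)$.

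Let $k(u)=\frac{d+2}2(1-|u|^2)_+$. This function is Lipschitz. On the unit ball, $k$ has mean one, $\nabla k$ has mean zero, and both are bounded by $d+2$. Let $\tilde f(x)$ be the mean of $f_0(y)k((y-x)/s_0)$ over $y\in B(x,s_0)$. Then $\tilde f$ is bounded and $C^1$. Subtracting $a_0$ from $f_0$ and using Cauchy--Schwarz gives
\[
(\tilde f(x)-a_0)^2\le Cd^2v_0,\qquad|\nabla\tilde f(x)|^2\le Cd^2v_0/s_0^2 .
\]
Therefore
\[
\Var_pf\le2\iint(f-\tilde f(x))^2\,\rmd\nu_x\,\mu(\rmd x)+2\Var_\mu\tilde f\le C(L+d^2+d^2P/s_0^2)\int\Theta\,\rmd\mu ,
\]
and the claim follows from the bound on $\Theta$.
\end{proof}

\begin{lemma}
\label{lem:near}
Let $p\le e^\eta G$, where $p$ and $G$ are probability densities and $G$ is log-concave with covariance $\Sigma$. Suppose that the singular values of $\Sigma^{-1/2}S$ lie in $[\sigma_-,\sigma_+]$, with $0<\sigma_-\le\sigma_+\le1/(18d)$. Then $(p,R_S)$ satisfies $\WP(A,s)$ with
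\[
A=Cd^5\sigma_-^{-2},\qquad s=C(d\sigma_++A\eta).
\]
\end{lemma}

\begin{proof}
After an affine change of variables, $G$ is isotropic. Put $\theta=9\sigma_+$, and let $G_\theta$ be the density of $(1-\theta)X$ for $X\sim G$. For $|v|\le1/9$, log-concavity and \textbf{F}2 give $G((1-\theta)x+\theta v)\ge e^{-Cd\theta}G(x)$. Hence $G_\theta(z)\le e^{Cd\sigma_+}G(z+u)$ whenever $|u|\le\sigma_+$.

Let $G'$ be the convolution of $G_\theta$ with the uniform law on $SB(0,1)$. Then $G'\le e^{Cd\sigma_+}G$. Since also $\int|p-G|\le2\eta$, we get
\[
\int|p-G'|\le C(\eta+d\sigma_+),\qquad\Dir_{G'}(f)\le C\,\Dir_G(f)\le C\,\Dir_p(f)+C\eta\|f\|_\infty^2 .
\]
By \textbf{F}3, the image of $G_\theta$ under $S^{-1}$ has Poincar\'e constant at most $Cd\sigma_-^{-2}$. Lemma~\ref{lem:smooth} with $L=0$ and $s_0=1$ then gives $\Var_{G'}f\le Cd^5\sigma_-^{-2}\Dir_{G'}(f)$. Conclude with $\Var_pf\le\Var_{G'}f+4\|f\|_\infty^2\int|p-G'|$.
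\end{proof}

The next lemma shows that weights known only up to a constant factor are good enough. This prevents the required accuracy from growing along the recursion.

\begin{lemma}
\label{lem:noise}
Let $p=F/\int F$, and let $(p,R)$ satisfy $\WP(A,s)$. Suppose that $Q(y,\cdot)$ is supported in $[e^{-2}F(y),e^2F(y)]$. Let $P=P[R,Q]$ and let $\Pi$ be the probability measure \eqref{eq:Pi}. For every initial law $\nu\ll\Pi$ and every $u>0$,
\[
\|\nu P^t-\Pi\|\le\nu(\rmd\nu/\rmd\Pi>u)+Cu\,(e^{-ct/A}+s)^{1/2}.
\]
\end{lemma}

\begin{proof}
For bounded $f(y,w)$, let $\bar f(y)$ and $v(y)$ be its mean and variance under $Q(y,\cdot)$. The measures $\Pi$ and $p(y)\rmd y\,Q(y,\rmd w)$ agree up to a factor $e^4$. Therefore
\[
\Var_\Pi f\le e^4(\Var_p\bar f+\E_pv),\qquad\langle f,(I-P)f\rangle_\Pi\ge\tfrac14e^{-4}\{\Dir_p(\bar f)+\E_pv\}.
\]
In the second bound, $\Dir_p(\bar f)$ comes from the moves $y'\sim R(y,\cdot)$ and Jensen's inequality, while $\E_pv$ comes from the moves $y'=y$. It follows that
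\[
\Var_\Pi f\le CA\,\langle f,(I-P)f\rangle_\Pi+Cs\|f\|_\infty^2 .
\]
Since $P$ is lazy and reversible, $\Var_\Pi Pf\le\Var_\Pi f-\langle f,(I-P)f\rangle_\Pi$. Iterating, with $\|Pf\|_\infty\le\|f\|_\infty$, gives $\Var_\Pi P^tf\le\|f\|_\infty^2(e^{-ct/A}+Cs)$. Apply this to $\rmd\nu/\rmd\Pi$ restricted to the set where it is at most $u$. The rest of $\nu$ contributes at most its mass.
\end{proof}

\subsection{The mass estimator}
\begin{proposition}
\label{prop:mass}
Assume \textbf{A}1 and \textbf{A}2. The parameters $N$, $n$, $t$ and $1/\sigma$ can be chosen at most $M^C$ so that the following holds for all $j\le J$, all windows $D$ of level $j$ and all $\beta\in[0,1]$. With probability at least $3/4$, $\Mass_j(D,\beta)$ is within a factor $e^{\alpha_j}$ of $Z(D,\beta)$, where
\[
\alpha_j=1+(J-j)/(2M)\le2 .
\]
For $j<J$ it makes at most $M^C$ calls to $\Mass_{j+1}$.
\end{proposition}

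\begin{proof}
If $\vol D=0$ or $\beta=0$ the output is exact. If $j=J$, then $V$ oscillates by at most $1$ on $D$. We proceed by downward induction on $j$. Put
\[
F_i(y)=Z(D\cap B(y,\lambda),\beta_i)/\omega_\lambda,\qquad p_i=F_i/Z(D,\beta_i).
\]
The functions $F_i$ are positive on the same set.

We first analyse an idealized run, in which every weight drawn from $Q_i(y,\cdot)$ is clipped to within a factor $e^{\alpha_{j+1}}$ of $F_i(y)$. Let $\Pi_i$ be the resulting invariant law \eqref{eq:Pi}, and let $\bar Z_i=\iint w\,Q_i(y,\rmd w)\,\rmd y$. Then $\bar Z_0=\vol D$, and $\bar Z_i$ is within a factor $e^{\alpha_{j+1}}$ of $Z(D,\beta_i)$. The initial particles are independent with law $\Pi_0$.

\emph{Step 1: consecutive temperatures.} We claim that
\begin{equation}
\label{eq:adjacent}
p_{i+1}\le e\,p_i,\qquad\int p_i^2/p_{i+1}\le e .
\end{equation}
Adding a constant to $V$ does not change $p_i$, so assume in this step that $\min_DV=0$. Write $Z(b)=Z(D,b)$. The function $\psi(b)=-\log\{Z(b)/\vol D\}$ is concave and nondecreasing, with $\psi(0)=0$. Shrinking $D$ by the factor $1/\kappa$ about a minimizer gives a subset of $D$ on which $V\le1$. Hence $\psi(1)\le H$, and $\psi'(b)\le H/b$ for $0<b\le1$.

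Put $\Delta=\beta_{i+1}-\beta_i$. For $i\ge1$ we have $\Delta\le\beta_i/(2H)$, and for $i=0$ we have $0\le\Delta V\le1$ on $D$. In both cases
\[
Z(\beta_i)\le eZ(\beta_i+\Delta),\qquad Z(\beta_i-\Delta)\le eZ(\beta_i).
\]
As $F_{i+1}\le F_i$, the first part of \eqref{eq:adjacent} follows. By Cauchy--Schwarz,
\[
F_i(y)^2/F_{i+1}(y)\le Z(D\cap B(y,\lambda),\beta_i-\Delta)/\omega_\lambda .
\]
So the integral in \eqref{eq:adjacent} is at most $Z(\beta_i-\Delta)Z(\beta_i+\Delta)/Z(\beta_i)^2\le e$.

In Steps 2--4, suppose that the particles entering stage $i$ are independent with law $\Pi_i$. Put $\zeta=1/(100\bar I^2)$.

\emph{Step 2: the ratio.} The variable $w'/w$ has mean $\bar Z_{i+1}/\bar Z_i$. By \eqref{eq:adjacent} it is at most $e^9$ times its mean. Take $n=\bar I(d+1)+\lceil CM^2\bar I^3\rceil$. By Chebyshev's inequality, the relative error of $\rho_i$ exceeds $1/(4M\bar I)$ with probability at most $1/(20\bar I)$.

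\emph{Step 3: the proposal matrix.} By Lemma~\ref{lem:lc}, $p_i\le e^\eta G_i$ with $G_i$ log-concave and
\begin{equation}
\label{eq:eta}
\eta\le Cd^2\Lambda/N .
\end{equation}
We shall take $N\ge10\Lambda$ and large enough that $\eta\le1$. Let $\Sigma_i$ be the covariance of $G_i$.

By \eqref{eq:adjacent}, $\int\min(G_i,G_{i+1})\ge e^{-2}$. Let $\varsigma$ and $\varsigma'$ be the standard deviations of a linear functional under these two laws, in either order. Chebyshev's inequality and \textbf{F}2 bound the overlap by $1/16+8\varsigma/\varsigma'$. Hence $c\Sigma_i\preceq\Sigma_{i+1}\preceq C\Sigma_i$.

Work in coordinates where $G_i$ is isotropic. The points $y_0,\dots,y_d$ are independent, with density at most $e^5G_i$. Let $Y=[y_1-y_0,\dots,y_d-y_0]$. Then $\E\|Y\|^2\le Cd^2$. By \textbf{F}2, each $y_k$ is within distance $\delta$ of the affine hull of the others with probability at most $C\delta$. For $k\ge1$, the reciprocal of this distance is the norm of the $k$th row of $Y^{-1}$. It follows that, with probability at least $1-\zeta$, the singular values of $\Sigma_{i+1}^{-1/2}S$ lie between
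\[
\sigma_-=c\sigma\zeta d^{-3/2}\qquad\text{and}\qquad\sigma_+=C\sigma d\zeta^{-1/2}.
\]

\emph{Step 4: the moves.} The remaining particles are independent of $S$ and of each other. After the weights are replaced, their common law $\nu$ has $\rmd\nu/\rmd\Pi_{i+1}\le Cp_i/p_{i+1}$ and position density at most $Cp_i$. By \eqref{eq:adjacent} and Markov's inequality, $\nu(\rmd\nu/\rmd\Pi_{i+1}>u)\le C/u$. On the event of Step 3, Lemmas~\ref{lem:near} and~\ref{lem:noise} show that, given $S$, each moved particle has law within
\[
C/u+Cu\,(e^{-ct/A}+d\sigma_++A\eta)^{1/2},\qquad A=Cd^5\sigma_-^{-2},
\]
of $\Pi_{i+1}$. Choose the parameters in the following order.
\begin{enumerate}[(a)]
\item Let $u$ be a large constant multiple of $n/\zeta$.
\item Choose $\sigma$ so that $d\sigma_+=u^{-4}$. This determines $A$.
\item Choose $t$ so that $e^{-ct/A}\le u^{-4}$.
\item Using \eqref{eq:eta}, choose $N\ge\max(M,10\Lambda)$ so that $A\eta\le u^{-4}$.
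\end{enumerate}
The choices (a)--(c) do not depend on $N$. None of the choices depends on $j$, $D$ or $\beta$, and $u$, $1/\sigma$, $t$ and $N$ can all be taken at most $M^C$. The error per particle is then at most $\zeta/n$. So the joint law of the particles after the stage is within $2\zeta$ of that of independent draws from $\Pi_{i+1}$.

\emph{Step 5: conclusion.} By induction on $i$, the particles entering stage $i$ are within $2i\zeta$ in total variation of independent draws from $\Pi_i$. Hence, outside an event of probability at most $2\bar I^2\zeta+1/20<1/10$, every $\rho_i$ has relative error at most $1/(4M\bar I)$. The output is then within a factor $e^{1/(2M)}$ of $\bar Z_I$, and so within a factor $e^{\alpha_j}$ of $Z(D,\beta)$.

The run draws at most $M^C$ weights. By the induction hypothesis and Hoeffding's inequality, medians of $C\log M$ runs ensure that, with probability at least $9/10$, clipping changes none of them. On that event the actual and idealized runs coincide.
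\end{proof}

\subsection{The outer chain}
\label{app:end}
\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $F(\ell,y)$ be the mean of $e^{-V}$ on $B(y,s_\ell)$, and let $Z=\int e^{-V}$. Consider first the chain whose weights are clipped to within a factor $e^2$ of $F$. Since $s_L\le1/\kappa$, clipping has no effect at $\ell=L$. The normalizing constant of its invariant law $\Pi$ is at most $e^2(L+1)Z$. Thus $\Pi(\ell=L)\ge e^{-2}/(L+1)$, and the conditional law of $y$ given $\ell=L$ is $\pi$.

We have $L\le1+2d\log\kappa$ and $1/s_0=N^2\le M^C$. By \textbf{A}3 and Lemma~\ref{lem:smooth}, the density proportional to $F$ satisfies $\WP(M^C,0)$ with $R^\circ$.

By \textbf{A}3, the covariance of $\pi$ has trace at most $d\Lambda$, so a ball of radius $\sqrt{2d\Lambda}$ carries half the mass. Hence $Z\le2\omega_{\sqrt{2d\Lambda}}\,e^{-\inf V}$. By \textbf{A}1 and \textbf{A}4, the initial law has density with respect to $\Pi$ at most
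\[
u=2e^{\Lambda+3}(L+1)\big(\kappa\sqrt{2d\Lambda}\big)^d,\qquad\log u\le M^C .
\]
By Lemma~\ref{lem:noise}, there is $t'\le M^C\log(1/\varepsilon)$ such that each run ends within $\varepsilon/(3n')$ of $\Pi$. Among $n'$ exact draws from $\Pi$, the probability that none has $\ell=L$ is at most $\varepsilon/3$. The clipped algorithm therefore has error at most $2\varepsilon/3$.

At most $n't'$ weights are estimated. By Proposition~\ref{prop:mass}, medians of $C\log(n't'/\varepsilon)$ runs of $\Mass_1$ ensure that clipping changes none of them, except with probability $\varepsilon/3$. Each such run makes at most $M^{C(J-1)}$ evaluations of $V$. With \eqref{eq:J}, the total is at most $M^{C\log K}\log^3(1/\varepsilon)$.
\end{proof}

For Remark~\ref{rem:local}, clip the weights at $\ell=L$ as well. The argument above still applies, with $\Pi(\ell=L)\ge e^{-4}/(L+1)$. The only change is that the conditional law $\tilde\pi$ of $y$ given $\ell=L$ is now known to be proportional to $\pi$ only on $B(x_*,R_*+1)$. The chain never leaves $B(x_*,R_*)$, so $\Pi(|y-x_*|>R_*)\le\varepsilon/(3n')$. As the weights are within a factor $e^2$ of $F$, both $\pi$ and $\tilde\pi$ give mass at most $C\varepsilon$ to the complement of $B(x_*,R_*+1)$. Hence $\|\pi-\tilde\pi\|\le C\varepsilon$.

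\section{Proof of Theorem \ref{thm:lower}}
\label{app:lower}
The notation of this appendix is independent of Section~\ref{sec:nsm} and Appendix~\ref{app:upper}, and $d$ is large. We construct a random potential with $J$ nested ridges. The ridge of level $j$ can be seen only from points very close to all the thinner ridges. We then show that locating it at one place requires locating the next ridge at about $d/J$ well separated places.

\subsection{The random target}
Let $J=\lfloor\log_2(k/C_1)\rfloor\ge1$ for a large constant $C_1$, and let $m=\lfloor d/(2J)\rfloor$. Write $x=(x_0,x_1,\dots,x_J)$, where $x_1,\dots,x_J\in\R^m$ and $x_0$ has dimension $m_0\ge d/2$. Put $x_{<j}=(x_0,\dots,x_{j-1})$. With $N=d^{12}$, $\Delta_1=1/32$ and $b_0=d^2$, define for $1\le j\le J$
\[
\delta_j=\frac{\Delta_j}N,\qquad a_j=\frac{\delta_j^2}N,\qquad\tau_j=\frac{a_j}N,\qquad\Delta_{j+1}=\frac{\tau_j}{10},\qquad b_j=\frac{4b_{j-1}}{\tau_j}.
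\]
The number $\Delta_j/(10N^4)$ is squared at each step, so $b_J\le d^{C2^J}$.

\emph{Random fields.} In the space of $x_{<j}$, take the grid of cubes of side $h=\delta_j/d$, translated by $lh(1,\dots,1)/(d+1)$ for each $l=0,\dots,d$. All cubes have diameter at most $\delta_j$. A given coordinate of a point is at distance less than $h/(2d+2)$ from the grid hyperplanes for at most one $l$. So each point lies in some cube at distance at least $h/(2d+2)$ from its boundary.

For each cube $Q$, let $\psi_Q$ be a smooth product bump with values in $[0,1]$. It is supported in the interior of $Q$ and equals $1$ at points at least that far from the boundary. For $1\le j\le J$ and $1\le i\le m$ put
\[
\xi_{ji}=\sum_QS_{jiQ}\,\psi_Q ,
\]
with all coefficients independent and uniform on $[0,1]$. With standard bumps, $\xi_{ji}$ and its first two derivatives are bounded by $Cd^6/\delta_j^2$. At every point, some coefficient enters $\xi_{ji}$ with weight exactly one.

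Let $\chi$ be a fixed smooth radial cutoff, equal to $1$ for $|x|\le2$ and to $0$ for $|x|\ge3$. Define $T(x)=z$ by
\[
z_0=x_0,\qquad z_{ji}=x_{ji}-a_j\,\chi(x)\,\xi_{ji}(x_{<j}).
\]
Then $\|T-\mathrm{id}\|_{C^2}\le Cd^{-5}\le d^{-2}$. So $T$ is a smooth diffeomorphism and $|\log\det DT|\le1$. Put $x_*=T^{-1}(0)$.

\emph{The potential.} Fix a smooth convex function $\phi$ on $[0,\infty)$ that equals $r^2$ on $[0,4]$ and is affine on $[5,\infty)$. The \emph{terms} are the function $w(x)=4b_J\{\phi(|x|)-1/4\}$ and the functions $\pm b_jz_{ji}(x)$. The latter are said to have level $j$.

Let $V^\circ$ be the maximum of the terms. Let $V$ be their expected maximum after adding to each an independent noise variable with a fixed smooth density supported in $[-1,1]$. As a function of the terms, this smoothed maximum is smooth, convex and nondecreasing, with first and second partial derivatives bounded by $C$. We have $|V-V^\circ|\le1$, and
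\begin{equation}
\label{eq:delete}
\text{deleting terms that are more than $2$ below the largest does not change $V$.}
\end{equation}
For $|x|\ge1$ we have $w\ge3b_J|x|$, while all other terms are at most $2b_J|x|$.

For $1\le j\le J+1$, call $x$ \emph{$j$-accurate} if $|x|\le1$ and $\max_i|z_{li}(x)|\le\tau_l$ for all $l$ with $j\le l\le J$.

\begin{lemma}
\label{lem:valid}
Every realization of $V$ satisfies \textbf{A}1--\textbf{A}4 with an absolute constant $\Lambda_0$, as well as (i) and (ii) of Theorem~\ref{thm:lower}. With probability at least $9/10$, $n$ independent draws from $\pi$ are all $1$-accurate, and their blocks $x_0$ are more than $2\Delta_1$ away from each other and from $0$.
\end{lemma}

\begin{proof}
The first two derivatives of $V$ are bounded by $Cd^2b_J^2\le d^{C_12^J}\le\kappa$. This gives \textbf{A}1 and (i). Since $V^\circ\ge0=V^\circ(x_*)$, \textbf{A}4 holds.

Let $\gamma$ be a curve such that $T\circ\gamma$ is affine. Then $|\gamma''|\le2d^{-2}|\gamma'|^2$, so $(|\gamma|^2)''\ge0$ where $|\gamma|<4$. Where $|\gamma|>3$ we have $\gamma''=0$. Thus $w\circ\gamma$ is convex. The other terms are affine along $\gamma$. So $V\circ T^{-1}$ and $U^\circ=V^\circ\circ T^{-1}$ are convex. This gives (ii). It also gives \textbf{A}2, with $W=0$ and the pullback of the Euclidean metric by $T$.

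The image of $\pi$ under $T$ is within a factor $e^4$ of the log-concave law $\nu\propto e^{-U^\circ}$. Since $U^\circ(z/2)\le U^\circ(z)/2$, we have $\int e^{-U^\circ/2}\le2^d\int e^{-U^\circ}$. Hence
\begin{equation}
\label{eq:tail}
\nu(U^\circ\ge t)\le2^de^{-t/2}.
\end{equation}
As $U^\circ(z)\ge d^2|z|$ for $|z|\ge2$, the second moment of $\nu$ is at most $C$. By \textbf{F}3, so is its Poincar\'e constant. A bounded change of density and the $2$-Lipschitz map $T^{-1}$ multiply this constant by at most $C$. This gives \textbf{A}3.

A point that is not $1$-accurate has $V^\circ\ge d^2$. By \eqref{eq:tail}, such points have $\pi$-probability at most $C2^de^{-d^2/2}$.

Finally, write $z=(z_0,z')$ and $\|z'\|_*=\max_{j,i}b_j|z_{ji}|$. We always have $U^\circ\ge\|z'\|_*$. Equality holds when $|z_0|\le1/4$ and $\|z'\|_*\le4d$, because then $w\le0$. Under the law proportional to $e^{-\|z'\|_*}$, the norm $\|z'\|_*$ has mean $Jm\le d$, so it is at most $4d$ with probability at least $3/4$. Consequently, for every $y$,
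\[
\pi(|x_0-y|\le1/16)\le C4^{-m_0}\le C2^{-d}.
\]
Since $n\le2^{d/3}$, a union bound completes the proof.
\end{proof}

\subsection{Counting the queries}
Fix the internal randomness of the algorithm and run it on the random target. Treat $x_*$ as a query made at time zero, and treat the $n$ outputs as $n$ final queries.

For $1\le j\le J+1$, call a query $x$ a \emph{$j$-anchor} if it is $j$-accurate and $|x_{<j}-x'_{<j}|>\Delta_j$ for all earlier $j$-anchors $x'$. The point $x_*$ is an anchor at every level. Let $A_j$ be the number of $j$-anchors other than $x_*$.

\begin{lemma}
\label{lem:count}
For each $1\le j\le J$, we have $A_{j+1}\ge mA_j/3$ with probability at least $1-Cd^{-9}$.
\end{lemma}

\begin{proof}
Condition on all fields of levels other than $j$. The terms of the other levels are then known functions of $x$, and it is known which points are $(j+1)$-accurate.

\emph{Step 1: a rule for revealing coefficients.} To \emph{open} coordinate $i$ at a $(j+1)$-anchor $x$ means to reveal $S_{jiQ}$ for all cubes $Q$ that meet $B(x_{<j},\delta_j)$. At $x_*$ we open all $m$ coordinates. The blocks of $x_*$ before $j$ are already known, and this opening determines the others.

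At a later $(j+1)$-anchor $x$, call $i$ \emph{old} if it was opened at an earlier $(j+1)$-anchor $x'$ with $|x_{<j}-x'_{<j}|\le2\delta_j$. Otherwise call it \emph{fresh}. We open all old coordinates. If there are fresh ones, we open the one with the largest $|z_{ji}(x)|$, called the leader. We also open every fresh coordinate for which $|z_{ji}(x)|$ is within $2\tau_j$ of the leader's value.

The opened coordinates suffice to answer all queries. If a query $x$ is not $(j+1)$-accurate, then either $|x|>1$ and $w$ dominates, or some term exceeds $4b_j$ while those of level $j$ are at most $2b_j$. By \eqref{eq:delete}, all terms of level $j$ can be deleted in a neighbourhood of $x$.

If $x$ is $(j+1)$-accurate, let $x'$ be the first $(j+1)$-anchor with $|x_{<j+1}-x'_{<j+1}|\le\Delta_{j+1}$. It may be $x$ itself. On the unit ball each $z_{ji}$ is a $2$-Lipschitz function of $x_{<j+1}$. So at $x$, the terms of coordinates not opened at $x'$ are below another term by at least $b_j(2\tau_j-4\Delta_{j+1})>2$, and can be deleted near $x$. The opened terms are known near $x$ because $\Delta_{j+1}<\delta_j$.

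\emph{Step 2: there are few fresh openings.} A \emph{script} of length $t$ is a sequence of $t$ ordered lists of distinct coordinates, possibly empty. The script of the true run lists the fresh coordinates opened at the first $t$ anchors of level $j+1$ after $x_*$, with the leader first in each list.

For a fixed script, define a modified run. At each of these anchors it opens the old coordinates and then the listed ones in order, and it stops if a listed coordinate is not fresh. It answers queries by making the deletions of Step 1. If the true run has this script, the two runs coincide through the openings at the $t$th anchor.

In the modified run, the choice of which coefficient to reveal depends only on the coefficients already revealed. The others therefore remain independent and uniform. When a fresh coordinate $i$ is opened at $x$, no coefficient $S_{jiQ}$ with $x_{<j}\in Q$ has yet been revealed, and one of them has weight one. So $z_{ji}(x)$ has conditional density at most $1/a_j$. If $i$ is not first in its list, then $|z_{ji}(x)|$ falls within $2\tau_j$ of the value for the first entry with conditional probability at most $8\tau_j/a_j=8/N$.

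Hence a given script of length $t$ with $t+u$ entries is the true script with probability at most $(8/N)^u$. For $u\ge t$, the number of such scripts is at most $(m+1)^{2t+u}\le d^{3u}$. The probability that, for some $t\ge1$, the first $t$ anchors have at least $2t$ fresh openings is thus at most
\[
\sum_{u\ge1}u\,(8d^3/N)^u\le Cd^{-9}.
\]
Outside this event, there are at most $2A_{j+1}$ fresh openings in all.

\emph{Step 3: the cost of a $j$-anchor.} Let $x\ne x_*$ be a $j$-anchor, and let $x'$ be the $(j+1)$-anchor associated with it in Step 1. Then $|z_{ji}(x')|\le\tau_j+2\Delta_{j+1}\le2\tau_j$ for all $i$. So all $m$ coordinates are opened at $x'$.

For each $i$, go back from $x'$ through earlier $(j+1)$-anchors. As long as $i$ is old at the current anchor, step to an anchor that makes it old. The first $m$ anchors on such a path have their blocks before $j$ within
\[
\Delta_{j+1}+2m\delta_j<\Delta_j/2
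\]
of $x_{<j}$. In particular, none of them is $x_*$.

Either some path contains $m$ distinct anchors, or each of the $m$ paths ends sooner, in a fresh opening. So the ball $B(x_{<j},\Delta_j/2)$ accounts for at least $m$ of the $A_{j+1}$ anchors, or for at least $m$ fresh openings. These balls are disjoint for different $j$-anchors. By Step 2, $mA_j\le A_{j+1}+2A_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
For every realization of $V$, the outputs have the properties in Lemma~\ref{lem:valid} with probability at least $9/10-1/2=2/5$. In that case the block $x_0$ of each output is within $\Delta_1$ of that of a $1$-anchor other than $x_*$, and these anchors are distinct. So $A_1\ge n$.

By Lemma~\ref{lem:count}, with probability at least $1-CJd^{-9}>3/5$ over the target and the algorithm, $A_{J+1}\ge(m/3)^JA_1$. The two events intersect, and so
\[
q+n\ge A_{J+1}\ge n(m/3)^J .
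\]
If $C_0$ is large enough, then $m/3\ge2\sqrt d$ and $J\ge\max(1,c\log k)$. Hence $q\ge n\,d^{J/2}$, which is the claimed bound.
\end{proof}

\end{appendices}
\end{document}
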